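\documentclass[aps,pra,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title{Universal Arrest of Weak Collapse and Release of Fast Atoms in Trapped Condensates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study analytically how three-body loss arrests the collapse of an attractive condensate. We use the three-dimensional Gross-Pitaevskii equation (GPE) in an arbitrary harmonic trap, without symmetry assumptions. For every initial state whose lossless evolution ends in Zakharov's weak collapse, we prove that the rescaled wave function converges to one universal solution as the loss rate $K_3$ tends to zero. This gives asymptotically exact laws for the peak density, the atom loss and the momentum distribution released when the collapse is interrupted. The fast atoms are isotropic, their number scales as $K_3^{1/2}$, and their energy scales as $K_3^{-1}$. No stability hypothesis is needed, because we prove that a shift of the collapse time is the only fastest growing perturbation of the self-similar profile.
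\end{abstract}

\maketitle

\section{Introduction}

A Bose-Einstein condensate with sufficiently strong attraction contracts until three-body recombination stops it. The standard model of this process is the GPE with a quintic damping term \cite{Kagan}. In the experiment of Donley {\em et al.} \cite{Donley} the collapse produced a burst of energetic atoms, and interrupting it produced jets.

Bao, Jaksch and Markowich \cite{BJM} simulated this experiment in three dimensions. They fitted the loss rate $K_3$ to the remnant numbers and collapse times, reproduced the jets, and found them sensitive to the initial state. Burst energies comparable to the measured ones appeared only for smaller $K_3$. Saito and Ueda \cite{Ueda} found numerically that the burst energy is proportional to $1/K_3$, and later measurements favored a small loss rate \cite{Altin}.

For small $K_3$ the accepted picture is the weak collapse of Zakharov \cite{Zakharov}, in which a self-similar spike shrinks until loss and attraction are comparable. Weak collapse has been observed in a box trap \cite{Eigen}. Morris {\em et al.} \cite{Morris} confirmed the predicted scaling of the peak density, and of the loss up to the peak, by simulations in a spherical box. They asked how a harmonic trap modifies the dynamics.

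To our knowledge these scaling laws for the weak collapse have not been derived rigorously. The damped equation has global solutions \cite{AS}, but this does not describe the arrest. Without loss, the self-similar solution was constructed by Donninger and Sch\"orkhuber \cite{DS}, and Li \cite{Li} showed that it is stable up to finitely many directions. Simulations indicate that it is stable and attracts anisotropic states \cite{Landman}. A proof of the corresponding spectral property is available for nearly mass-critical nonlinearities \cite{Li2}, and we know of none for the GPE. This matters because the loss itself perturbs the solution. A sufficiently fast instability would destroy the self-similar regime before the predicted density is reached.

In this paper we exclude such an instability (Proposition~\ref{gap}). We then prove that the arrest of every weak collapse is described by the same parameter-free solution (Theorem~\ref{main}). The initial state is held fixed as $K_3\to0$, and the trap drops out. This determines, to leading order, how the density, loss and released atoms simulated in \cite{BJM} depend on $K_3$ in a single collapse event.

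The method rests on a comparison of growth rates. At a time $|t|$ before the singularity the relative strength of the loss is proportional to $1/|t|$. Perturbations that grow more slowly are harmless, even if they are unstable. We exclude the others, apart from a time shift, by a modified energy and a trace argument. We use the computer-assisted existence theorem of \cite{DS}. All further numerical estimates are finite arithmetic with one explicit polynomial.

Section~\ref{model} introduces the model and the analytical tools. In Sec.~\ref{results} we prove the main theorem and apply it to the loss, the jets and the bursts. We conclude in Sec.~\ref{concl}. The Appendix contains the estimates on the profile.

\section{Model and analytical method}
\label{model}

\subsection{Model}

For atoms of mass $m$ and scattering length $a<0$ in a harmonic trap, the GPE is
\begin{equation}
i\hbar\psi_t=\Big(-\frac{\hbar^2\Delta}{2m}+V_{\rm trap}+\frac{4\pi\hbar^2a}{m}|\psi|^2-\frac{i\hbar K_3}{2}|\psi|^4\Big)\psi .
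\end{equation}
Balancing dispersion, attraction and loss gives the length, time, energy, density and atom number
\begin{equation}\label{scales}
l_*=\frac{\sqrt{mK_3/\hbar}}{8\pi|a|},\quad t_*=\frac{2ml_*^2}{\hbar},\quad E_*=\frac{\hbar}{t_*},\quad n_*=\frac{8\pi\hbar|a|}{mK_3},\quad N_*=n_*l_*^3 .
\end{equation}

\subsection{Dimensionless GPE}

We measure lengths in a fixed unit $l_0$ and times in units of $2ml_0^2/\hbar$. Then $u=l_0\sqrt{8\pi|a|}\,\psi$ solves
\begin{equation}\label{gpe}
iu_t=-\Delta u+\sum_{j=1}^3\omega_j^2x_j^2\,u-|u|^2u-i\gamma|u|^4u,\qquad \gamma=l_*^2/l_0^2,
\end{equation}
where the $\omega_j\ge0$ are arbitrary. The loss rate fitted in \cite{BJM} corresponds to $\gamma=3.25\times10^{-4}$ when $l_0$ is the axial oscillator length. We write $u^\gamma$ for the solution with a given Schwartz initial state $u_0$.

We use the following result \cite{DS}. There are $\alpha=0.917356\ldots$ and a smooth radial function $Q$ such that
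\begin{equation}\label{profile}
\Delta Q+i\alpha(D+\zeta)Q+|Q|^2Q=0,\qquad D=\xi\cdot\nabla,\quad \beta=1/\alpha,\quad \zeta=1+i\beta .
\end{equation}
It satisfies $|Q|+|DQ|=O(1/|\xi|)$ and, after a choice of phase, $Q(0)=1.88566\pm2\times10^{-5}$. Set
\[
\rho=|Q|^2,\qquad Q_1=(D+\zeta)Q,\qquad \cS_\ell f=\ell^\zeta f(\ell\,\cdot),\qquad \ell(t)=\sqrt{-2\alpha t}\quad(t<0).
\]
Then $\cS_{\ell(t)}^{-1}Q$ solves Eq.~(\ref{gpe}) without trap and loss. We show in the Appendix that, for all $j\ge0$,
\begin{equation}\label{decay}
D^jQ_1=O(|\xi|^{-3}),\qquad Q=c|\xi|^{-\zeta}+O(|\xi|^{-3}),\quad c\ne0 .
\end{equation}

Since $Q\notin L^2$, we work in $X=\{f\in L^6:\nabla f\in H^1\}$ with norm $\|\nabla f\|_{H^1}$. By Sobolev's inequality, $X\subset L^\infty$, multiplication by an element of $X$ is bounded on both $X$ and $H^2$, and a product of three elements of $X$ lies in $H^2$. All spaces are regarded as real.

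We call $u_0$ {\em weakly collapsing} if the lossless solution $u^0$ exists on $[0,t_c)$ and, for some point $x_c$ and phase $\vartheta$,
\begin{equation}\label{weak}
e^{-i\vartheta}\cS_{\ell(t)}\big[u^0(t_c+t,x_c+\cdot)\big]\to Q\quad\text{in $X$ as }t\uparrow0 .
\end{equation}
No rate of convergence is assumed. Proposition~\ref{exist} shows that such states exist in every trap.

\subsection{Analytical method}

{\em Removal of the trap.} For small $|t|$ let $b_j=\cos2\omega_jt$ and $\kappa=(b_1b_2b_3)^{-1}$. The standard scaling transformation \cite{Castin}
\begin{equation}\label{lens}
u(t_c+t,x)=e^{i\vartheta}\kappa^{1/2}e^{i\sum_j\dot b_jx_j^2/4b_j}\,v\big(t,(x_j/b_j)_j-x_c\big)
\end{equation}
gives
\begin{equation}\label{veq}
iv_t+\sum_jb_j^{-2}\partial_j^2v+\kappa|v|^2v+i\gamma\kappa^2|v|^4v=0 .
\end{equation}

This transformation does not change the limits we consider. Indeed, a solution $f$ of either equation satisfies
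\[
\frac{d}{dt}\||x|^2f\|_2\le C\||x|\nabla f\|_2,\qquad \||x|\nabla f\|_2^2\le\||x|^2f\|_2\|\Delta f\|_2+3\|f\|_2^2 .
\]
We shall always have $\|\Delta f\|_2\le C(|t|+\gamma)^{-3/4}$, so $\||x|^2f\|_2$ stays bounded. After rescaling by $\ell\asymp(|t|+\gamma)^{1/2}$, derivatives of the phase in Eq.~(\ref{lens}) therefore contribute $O(\ell^{5/2})$ to the $X$ norm. The phase factor itself tends to $e^{i\vartheta}$ pointwise, and the remaining dilation and translation tend strongly to the identity.

{\em The step map.} Fix $\Lambda>1$. For solutions of Eq.~(\ref{veq}) define
\[
\Phi_{\ell,\lambda}:\ \cS_{\ell(t)}v(t)\mapsto\cS_{\ell(t/\Lambda)}v(t/\Lambda),\qquad \ell=\ell(t),\quad\lambda=\gamma/\ell^2 .
\]
In rescaled variables this is an evolution over a fixed time, with loss $\lambda$ and with $b_j,\kappa=1+O(\ell^4)$. By Duhamel's formula and the product estimates, $\Phi_{\ell,\lambda}$ is defined and smooth near $Q$ in $X$ for small $\ell,\lambda\ge0$. Moreover,
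\begin{equation}\label{source}
\|\Phi_{\ell,\lambda}(f)-\Phi_{\ell,0}(f)\|_{H^2}\le C\lambda,\qquad \|\Phi_{\ell,0}(Q)-Q\|_X\le C\ell^4,
\end{equation}
and $\Phi_{\ell,\lambda}(f+w)-\Phi_{\ell,0}(f)\in H^2$ depends continuously on $f\in X$, $w\in H^2$ and $\ell$. The derivative $L=\Phi_{0,0}'(Q)$ equals $e^{\tau\cL}$, where $\Lambda=e^{2\alpha\tau}$ and
\[
\cL w=i(\Delta w+2\rho w+Q^2\bar w)-\alpha(D+\zeta)w .
\]
Time translation gives $\cL Q_1=2\alpha Q_1$.

\begin{lemma}\label{step}
Let $(Y,\sigma)=(H^2,\frac14)$ or $(X,-\frac14)$. On $Y$, the operator $L$ is the sum of a compact operator and one of norm at most $\Lambda^\sigma$. As $(f,\ell,\lambda)\to(Q,0,0)$, with $f$ converging in $X$,
\[
\limsup\|\Phi'_{\ell,\lambda}(f)-L\|_{Y\to Y}\le2\Lambda^\sigma .
\]
\end{lemma}

\begin{proof}
Take a sequence of parameters tending to $(Q,0,0)$. Let $\mathcal U_n(t)$ be the propagator of the second order part of the rescaled equation. It is unitary on $Y$ and converges strongly, as does its inverse. Write the derivative as $\cS_{\Lambda^{-1/2}}\mathcal U_n+K_n$. The first term has norm at most $\Lambda^\sigma$. By Gronwall's inequality,
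\[
\|K_nw\|_Y\le C\int\|M_n(t)\,\mathcal U_n(t)w\|_Y\,dt,
\]
where $M_n$ is the linearized nonlinearity. Its coefficients converge in $X$, uniformly in $t$.

Suppose that $w_n\rightharpoonup0$ in $Y$. The one-dimensional smoothing estimate \cite{KPV},
\[
\sup_x\int\big||\partial_x|^{1/2}e^{it\partial_x^2}h\big|^2dt\le C\|h\|_2^2,
\]
applies in each coordinate after a change of the time variable. It bounds $\mathcal U_nw_n$ in $L^2_tH^{5/2}_{\rm loc}$. By Rellich's theorem, $\mathcal U_n(t)w_n\to0$ in $H^1_{\rm loc}$ for each $t$. Hence $\mathcal U_nw_n\to0$ in $L^2_tH^2_{\rm loc}$. Approximating the coefficients of $M_n$ by test functions gives $K_nw_n\to0$.

The same argument shows that the strong limit $K$ of $K_n$ is compact. Together these facts give $\|K_n-K\|\to0$.
\end{proof}

We next introduce two quadratic forms,
\begin{align*}
G(w)&=\int|\nabla w|^2+(5-2\rho)|w|^2-\re(Q^2\bar w^2),\\
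B(w)&=\int|\nabla w|^2+\big(3-2\rho+\tfrac45\re\bar QQ_1\big)|w|^2-\re\big\{\big[(1+2i\beta)Q^2-\tfrac25QQ_1\big]\bar w^2\big\},
\end{align*}
and the symplectic form $\Omega(w,w')=\im\int\bar ww'$. The following lemma is proved in the Appendix.

\begin{lemma}\label{coercive}
Let $0\ne w\in H^1$. Then $G(w)>0$. If $G(Q_1,w)=\Omega(Q_1,w)=0$, then also $B(w)>0$.
\end{lemma}

\begin{proposition}\label{gap}
There are an invariant splitting $H^2=\mathbb RQ_1\oplus Y_s$ and a number $\nu_0<1$ such that $\|e^{\tau\cL}|_{Y_s}\|\le Ce^{2\alpha\nu_0\tau}$ for $\tau\ge0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{step}, the spectrum of $L$ outside the disc of radius $\Lambda^{1/4}$ consists of isolated eigenvalues of finite multiplicity. Let $E$ be the real spectral subspace of those of modulus at least $\Lambda$. It is finite dimensional and contains $Q_1$. It is invariant under $\cL$, whose eigenvalues on $E$ have real parts at least $2\alpha$. It suffices to show that $E=\mathbb RQ_1$.

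Let $w(\tau)$ and $w'(\tau)$ be solutions of $w_\tau=\cL w$ in $H^2$, and put $H(w)=G(w)-5\|w\|_2^2$. Differentiating in the unscaled variables, where $H^2$ regularity suffices, gives
\begin{align*}
\partial_\tau\Omega(w,w')&=\alpha\Omega(w,w'),\qquad
\partial_\tau\|w\|_2^2=\alpha\|w\|_2^2+2\re\int iQ^2\bar w^2,\\
\partial_\tau H&=-\alpha H-\alpha\int\big[4\re(\bar QQ_1)|w|^2+2\re(QQ_1\bar w^2)\big].
\end{align*}
As $\tau\to-\infty$, solutions in $E$ are bounded by $e^{2\alpha\tau}$ times a polynomial. The first identity therefore forces $\Omega=0$ on $E$. The other two combine to $\partial_\tau G=4\alpha G-5\alpha B$.

Complete the normalized vector $Q_1$ to a $G$-orthonormal basis of $E$ by vectors $e_1,\dots,e_d$. Then
\[
0\le\operatorname{tr}_E(\cL-2\alpha)=-\tfrac52\alpha\sum_{k=1}^dB(e_k).
\]
Every $B(e_k)$ is positive by Lemma~\ref{coercive}, so $d=0$.
\end{proof}

{\em Construction of orbits.} We use the Lyapunov-Perron method in the following form. Let $Y=Y_u\oplus Y_s$ be an invariant splitting, with projections $\pi_u,\pi_s$ and norm $\max(\|\pi_uw\|,\|\pi_sw\|)$. Let $\Psi_j$ be maps on balls of radii $\epsilon_j$, where $\epsilon_{j+1}=\Lambda^\nu\epsilon_j$. Suppose that
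\begin{equation}\label{hyp}
\|(L|_{Y_u})^{-1}\|\le\tfrac14\Lambda^{-\nu},\quad \|L|_{Y_s}\|\le\tfrac18\Lambda^\nu,\quad \operatorname{Lip}(\Psi_j-L)\le\tfrac18\Lambda^\nu,\quad\|\Psi_j(0)\|\le\tfrac18\epsilon_{j+1}.
\end{equation}
The recursion $w_{j+1}=\Psi_j(w_j)$ is equivalent to
\begin{equation}\label{LP}
\pi_sw_j=\pi_s\Psi_{j-1}(w_{j-1}),\qquad \pi_uw_j=L^{-1}\pi_u\big[w_{j+1}-(\Psi_j-L)(w_j)\big].
\end{equation}
By Eq.~(\ref{hyp}), the right-hand sides preserve the bounds $\|w_j\|\le\epsilon_j$. They have Lipschitz constant at most $1/2$ in the norm $\sup_j\|w_j\|/\epsilon_j$.

\section{Results}
\label{results}

We first determine the wave function during the arrest. From it we obtain the dependence of the collapse on the loss rate, and then the properties of the released atoms.

\subsection{Nature of the collapse}

\begin{theorem}\label{main}
There are $\nu\in(\frac12,1)$ and a radial solution $U\in C(\mathbb R;X)$ of
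\begin{equation}\label{inner}
iU_s+\Delta U+|U|^2U+i|U|^4U=0,\qquad \|\cS_{\ell(s)}U(s)-Q\|_{H^2}=O(|s|^{-\nu})\quad(s\to-\infty),
\end{equation}
with the following property. For every harmonic trap and every weakly collapsing $u_0$ there are times $t_\gamma=t_c+O(\gamma^\nu)$ such that
\begin{equation}\label{limit}
e^{-i\vartheta}\gamma^{\zeta/2}\,u^\gamma(t_\gamma+\gamma s,\;x_c+\sqrt\gamma\,\xi)\longrightarrow U(s,\xi)\qquad(\gamma\to0)
\end{equation}
in $X$, uniformly on bounded intervals of $s$.
\end{theorem}

\begin{proof}
Use the splitting of Proposition~\ref{gap} and fix $\nu\in(\max(\nu_0,\frac12),1)$. Choose $\Lambda$ large and then $\eta>0$ small. For $j\le0$ put $\lambda_j=\eta\Lambda^j$ and $\epsilon_j=\lambda_j^\nu$. By Lemma~\ref{step} and Eq.~(\ref{source}), the maps
\begin{equation}\label{Psi}
\Psi_j(w)=\Phi_{\ell,\lambda_j}(f+w)-\Phi_{\ell,0}(f)
\end{equation}
satisfy Eq.~(\ref{hyp}) on $H^2$ for all $(f,\ell)$ in a fixed neighborhood of $(Q,0)$. The constants $\nu,\Lambda,\eta$ do not depend on $u_0$ or on the trap.

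{\em Step 1: construction of $U$.} Take $(f,\ell)=(Q,0)$ and impose $\pi_uw_0=0$. Then Eq.~(\ref{LP}) has a unique solution $(W_j)_{j\le0}$ with $\|W_j\|\le\epsilon_j$. It is radial by uniqueness. With $s_j=-1/(2\alpha\lambda_j)$, the relations $\cS_{\ell(s_j)}U(s_j)=Q+W_j$ define a solution of Eq.~(\ref{inner}) for $s\le s_0$.

{\em Step 2: $U$ is global.} As long as $U$ exists in $X$, the difference $U-U(s_0)$ is continuous in $H^2$ and $C^1$ in $L^2$. The symmetric part of the Jacobian of $U\mapsto i|U|^2U-|U|^4U$ is at most $|U|^2-|U|^4\le\frac14$. Applied to difference quotients in $s$, this bounds $\|U_s\|_2$, and hence $\|U-U(s_0)\|_2$, on bounded intervals.

Write $\bar U\nabla U/|U|=p+iq$ with real vectors $p,q$. Then
\[
-\int\Delta\bar U\,|U|^4U=\int|U|^4\big(5|p|^2+|q|^2-4i\,p\cdot q\big).
\]
The imaginary part of this number is at most $2/3$ of its modulus. Therefore
\[
\|\Delta U+i|U|^4U\|_2^2\ge\tfrac13\big(\|\Delta U\|_2^2+\|U\|_{10}^{10}\big).
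\]
The cubic term is absorbed by the pointwise bound $|U|^6\le\varepsilon|U|^{10}+C_\varepsilon(|U(s_0)|^6+|U-U(s_0)|^2)$. Thus $\|\Delta U\|_2$, and with it $\|U\|_X$, stays bounded on bounded intervals.

{\em Step 3: a time shift moves the unstable coordinate.} Let $v^0$ and $h$ be the transforms (\ref{lens}) of $u^0$ and $\partial_tu^0$. Along any geometric sequence of times $t/\Lambda^n$, the rescaled functions $h_n$ obey the linearized recursion. By Eqs.~(\ref{gpe}) and (\ref{weak}), $\ell^2h_n\to\alpha Q_1$ in $L^2_{\rm loc}$. Hence $\|h_n\|\ge c'\Lambda^n$ for large $n$, with $c'>0$.

If $\|\pi_sh_n\|\ge\|\pi_uh_n\|$ held for all large $n$, Eq.~(\ref{hyp}) would give $\|h_{n+1}\|\le\frac14\Lambda^\nu\|h_n\|$, a contradiction. So every such sequence contains arbitrarily late times at which
\begin{equation}\label{cone}
\|\pi_sh_n\|<\|\pi_uh_n\| .
\end{equation}
This condition is open in time, and the sequences are parametrized by a circle. There is therefore a compact set $J$ of negative times that meets every sequence and on which Eq.~(\ref{cone}) holds. We take $J$ so close to $0$ that $(\cS_{\ell(t)}v^0(t),\ell(t))$ lies in the neighborhood above for all $t\in[\min J,0)$.

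{\em Step 4: choice of $t_\gamma$.} Let $t_j=\gamma s_j$ and $\ell_j=\ell(t_j)$, so that $\gamma/\ell_j^2=\lambda_j$. For small $\gamma$ choose $k<0$ with $t_k\in J$. Let $v^{\gamma,\delta}$ be the transform of $u^\gamma(\cdot+\delta)$, and put
\[
w_j(\delta)=\cS_{\ell_j}\big(v^{\gamma,\delta}-v^0\big)(t_j).
\]
Then $w_{j+1}=\Psi_j(w_j)$, with $(f,\ell)=(\cS_{\ell_j}v^0(t_j),\ell_j)$ in Eq.~(\ref{Psi}).

Since $J$ is separated from the singularity, $w_k(\delta)=\delta\,\cS_{\ell_k}h(t_k)+O(\delta^2+\gamma)$ in $H^2$. On the other hand, $\epsilon_k\asymp\gamma^\nu\gg\gamma$. By Eq.~(\ref{cone}) there is an interval of shifts $\delta=O(\gamma^\nu)$ on which $\|w_k\|\le\epsilon_k$ and $\pi_uw_k$, regarded as a real number, runs between $-\epsilon_k$ and $\epsilon_k$.

If this holds at step $j$, then Eq.~(\ref{hyp}) gives
\[
\|\pi_sw_{j+1}\|\le\tfrac38\epsilon_{j+1},\qquad |\pi_uw_{j+1}-\Lambda\pi_uw_j|\le\tfrac14\epsilon_{j+1},\qquad \Lambda\epsilon_j\ge4\epsilon_{j+1}.
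\]
By continuity it also holds at step $j+1$ on a subinterval. We thus find $\delta$ such that $\|w_j\|\le\epsilon_j$ for $k\le j\le0$ and $\pi_uw_0=0$. Set $t_\gamma=t_c+\delta$. Filling in the intermediate times gives
\begin{equation}\label{apriori}
\|\cS_{\ell(t)}v^{\gamma,\delta}(t)\|_X\le C,\qquad t_k\le t\le t_0 .
\end{equation}

{\em Step 5: convergence.} As $\gamma\to0$ we have $k\to-\infty$. For each fixed $j$, the map $\Psi_j$ of Step 4 converges pointwise to that of Step 1. Put
\[
d=\sup_{j\le0}\ \limsup_{\gamma\to0}\|w_j-W_j\|/\epsilon_j\le2 .
\]
Subtracting the two versions of Eq.~(\ref{LP}) gives $d\le d/2$, so $d=0$. Hence $\cS_{\sqrt\gamma}\,v^{\gamma,\delta}(\gamma s_j)\to U(s_j)$ in $X$ for every $j$.

The coefficients of the rescaled equation converge to those of Eq.~(\ref{inner}), and its linear propagator converges strongly. Since $U$ is global, Duhamel's formula and Gronwall's inequality extend the convergence to every bounded interval of $s$. Undoing Eq.~(\ref{lens}) gives Eq.~(\ref{limit}).
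\end{proof}

The next statement is a version, with a trap, of the finite codimension stability in \cite{Li}.

\begin{proposition}\label{exist}
In every harmonic trap there is a nonempty open set of Schwartz functions each of which becomes weakly collapsing after a correction from a fixed finite-dimensional space.
\end{proposition}

\begin{proof}
Use Lemma~\ref{step} with $Y=X$. Choose $\nu\in(-\frac14,0)$ such that $L$ has no spectrum of modulus $\Lambda^\nu$. Let $Y_u$ be the finite-dimensional spectral subspace for larger moduli. Put $\ell_j=\ell_0\Lambda^{-j/2}$ and $\Psi_j(w)=\Phi_{\ell_j,0}(Q+w)-Q$ for $j\ge0$. Then Eq.~(\ref{hyp}) holds if we take $\Lambda$ large, then $\epsilon_0$ small, and then $\ell_0$ small.

For each prescribed $\pi_sw_0$ of norm at most $\epsilon_0$, Eq.~(\ref{LP}) gives an orbit tending to zero. Its initial point satisfies $\pi_uw_0=\varphi(\pi_sw_0)$, where $\varphi$ is continuous and $\|\varphi\|\le\epsilon_0/2$.

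Choose an affine map $A:Y_u\to C_c^\infty$ with $\|A(p)-Q-p\|\le\epsilon_0/4$ for $\|p\|\le\epsilon_0$. By Brouwer's theorem, some $w_0=A(p)-Q$ lies on the graph of $\varphi$. This remains true when a small Schwartz function is added to $A$. Equation~(\ref{lens}) turns these data into the required states.
\end{proof}

\subsection{Dependence on the three-body loss rate}

From now on the initial state is weakly collapsing and we use physical units. We write $\tau_{\rm evolve}=t_\gamma+st_*$ with $s$ fixed. All limits refer to $K_3\to0$.

\subsubsection{Peak density and lost atoms}

Theorem~\ref{main} gives
\begin{equation}\label{laws}
\frac{\max_x|\psi|^2}{n_*}\to\|U(s)\|_\infty^2,\qquad
-\frac{t_*\dot N}{N_*}\to2\|U(s)\|_6^6,\qquad
\frac{N(0)-N(\tau_{\rm evolve})}{N_*}\to2\int_{-\infty}^s\|U\|_6^6\,ds' .
\end{equation}
The first two limits follow from $X\subset L^6\cap L^\infty$ and $\partial_t\|u\|_2^2=-2\gamma\|u\|_6^6$. For the third, Eq.~(\ref{apriori}) dominates the rescaled integrand by $C|s'|^{-3/2}$ for $s'\le s_0$. The times before $t_k$ contribute only $O(\sqrt\gamma)$.

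All three limits are finite and positive. Thus the peak density scales as $|a|/K_3$, the loss as $K_3^{1/2}/a^2$, and the loss per unit time as $K_3^{-1/2}$. These are the laws predicted in \cite{Zakharov} and found numerically in \cite{Morris}. Their prefactors are the same for all harmonic traps and all weakly collapsing states.

\subsubsection{Collapse time}

The arrest occurs within $O(K_3^\nu)$ of the lossless collapse time. At leading order the collapse time therefore carries no information about $K_3$. The loss rate is instead encoded in the duration $t_*\propto K_3$ of the event and in the quantities of Eq.~(\ref{laws}).

\subsection{Jet formation}

We model the interruption by switching off interaction and loss suddenly at $\tau_{\rm evolve}$. The atoms are then released with the momentum distribution they have at that instant. Let $\mathcal A$ be a measurable set of wave vectors at a positive distance from zero. By Eq.~(\ref{limit}) and Plancherel's theorem,
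\begin{equation}\label{spectrum}
\frac{N(l_*k\in\mathcal A)}{N_*}\to\int_{\mathcal A}|\hat U(s,k)|^2d^3k,\qquad \frac{E_{\rm kin}}{N_*E_*}\to\|\nabla U(s)\|_2^2 .
\end{equation}

By Eqs.~(\ref{decay}) and (\ref{inner}) and Step 2, $U(s)-c|\xi|^{-\zeta}\in L^2$ for every $s$. The unitary Fourier transform of $|\xi|^{-\zeta}$ has squared modulus $\beta\coth(\pi\beta/2)|k|^{-4}$. Hence
\begin{equation}\label{tail}
\int_{|k|>k_0}|\hat U(s,k)|^2d^3k=\frac{4\pi|c|^2\beta\coth(\pi\beta/2)}{k_0}\big(1+O(k_0^{1/2})\big),\qquad k_0\to0 .
\end{equation}
In this integrated sense the spectrum has a $k^{-4}$ range below $1/l_*$. Since $N_*/l_*=1/(8\pi|a|)$, its amplitude depends neither on $K_3$ nor on $s$.

Because $U$ is radial, the limit (\ref{spectrum}) is isotropic in every trap. The radial jets of \cite{Donley} therefore cannot be the fast component of a single weak collapse in this limit. This is consistent with their interpretation as interference between several spikes \cite{Ueda}.

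The sensitivity to initial conditions can also be made precise. The state $u^\gamma(\gamma s')$, with fixed $s'>0$, differs from $u_0$ by $O(K_3)$. Starting from it and keeping $\tau_{\rm evolve}$ fixed replaces $s$ by $s+s'$ in Eq.~(\ref{spectrum}). By Eq.~(\ref{inner}), $\|\nabla U(s)\|_2^2$ decays like $|s|^{-1/2}$ as $s\to-\infty$. For suitable $s$ and $s'$, a perturbation that vanishes with $K_3$ thus changes the released energy by as large a factor as we wish.

The offset of the initial cloud used in \cite{BJM} has no such effect. Equation~(\ref{veq}) is translation invariant, also when interaction and loss depend on time. An offset therefore only carries the density rigidly along a classical orbit, as is known for the lossless equation \cite{Kohn}. The asymmetry and the changes in jet number reported after an offset must come from the fixed observation window or from the discretization.

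\subsection{Bursts of atoms}

Fix $k_0>0$ small enough that the integral in Eq.~(\ref{tail}) is positive, and consider the released atoms with kinetic energy above $k_0^2E_*$. By Eq.~(\ref{limit}), their number and mean kinetic energy are asymptotically
\[
N_*\int_{|k|>k_0}|\hat U|^2\ \propto\ \frac{K_3^{1/2}}{a^2},\qquad
E_*\,\frac{\int_{|k|>k_0}|k|^2|\hat U|^2}{\int_{|k|>k_0}|\hat U|^2}\ \propto\ \frac{a^2}{K_3}.
\]
A fixed smooth state therefore releases arbitrarily energetic atoms as $K_3$ decreases. For an interrupted collapse, this proves the energy scaling found numerically in \cite{Ueda} and quantifies the trend noted in \cite{BJM}. Under the assumption $K_3\propto a^2$ made in \cite{BJM}, the energy scale is independent of the scattering length.

\section{Conclusions}
\label{concl}

We have shown that weak three-body loss arrests every weak collapse in a harmonic trap through the same solution $U$. The peak density, the atom loss and the spectrum of fast atoms released by an interruption follow from it, with the scales of Eq.~(\ref{scales}). The proof also shows that the time shift is a simple and strictly dominant mode of the self-similar solution.

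Two questions remain open. We have not proved that a particular experimental state, such as a Gaussian, is weakly collapsing, although simulations suggest that this behavior is generic \cite{Landman}. The theorem also covers only times up to an arbitrary fixed multiple of $t_*$ after the first arrest. It does not determine the final remnant or the escape of a burst from an uninterrupted collapse.

\appendix*
\section{Estimates on the profile}

We write $r=|\xi|$, $R=r^2\rho$, $\Gamma=R+i\beta\zeta$ and $Q_2=(D+2+\zeta)Q_1$. Radial integrals and norms use the measure $r^2dr$ unless $dr$ is displayed.

\subsection{Decay}

Differentiating Eq.~(\ref{profile}) gives
\begin{equation}\label{second}
\begin{aligned}
\Delta Q_1+i\alpha Q_2+2\rho Q_1+Q^2\bar Q_1&=0,\\
\Delta Q_2+i\alpha(D+4+\zeta)Q_2+2\rho Q_2+Q^2\bar Q_2&=-2\bar QQ_1^2-4Q|Q_1|^2 .
\end{aligned}
\end{equation}
Since $r^2\Delta=D(D+1)$ on radial functions, we also have
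\begin{equation}\label{first}
\begin{aligned}
(D-i\beta+i\alpha r^2)Q_1&=-h_1,& h_1&=\Gamma Q,\\
(D-2-i\beta+i\alpha r^2)Q_2&=-h_2,& h_2&=[(1+\zeta)(2+\zeta)+2R]Q_1+r^2Q^2\bar Q_1 .
\end{aligned}
\end{equation}
As $Q_1\to0$ at infinity, the first equation gives
\[
r^{-i\beta}Q_1(r)=\frac12\int_0^\infty e^{i\alpha x/2}\,\phi(r^2+x)\,dx,\qquad \phi(r^2)=r^{-2-i\beta}h_1(r).
\]

Suppose that $D^jQ=O(1/r)$ for $j\le k$, which is known for $k=1$. One integration by parts gives $D^jQ_1=O(r^{-3})$ for $j<k$. Direct estimation gives $D^kQ_1=O(1/r)$, so the supposition holds for $k+1$. Since $(r^\zeta Q)'=r^{i\beta}Q_1$, Eq.~(\ref{decay}) follows. If $c$ vanished, the self-similar solution would have a finite mass proportional to $\ell(t)$, contradicting mass conservation.

\subsection{The region $r\le3$}

Let $(y,y_1,y_2)=(Q,Q_1,Q_2)/Q(0)$ and $n=Q(0)^2=3.55571\pm8\times10^{-5}$. Introduce
\[
z=\frac1{1+4r^2/9},\qquad\theta=\frac{3-5z}2,\qquad D=5z(1-z)\partial_\theta .
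\]
The interval $0\le r\le3$ becomes $-1\le\theta\le1$. With the Chebyshev polynomials $T_k$, define $\tilde y=1+\frac25\int_{-1}^\theta\sum_{k=0}^9d_kT_k\,d\theta$, where
\[
\begin{array}{c|r||c|r}
k&10^6d_k&k&10^6d_k\\\hline
0&-1024679-209069i&5&-867+3356i\\
1&-91868+187143i&6&-221+1207i\\
2&-33789+71368i&7&-50+436i\\
3&-10653+26051i&8&-8+158i\\
4&-3135+9358i&9&57i
\end{array}
\]
As in \cite{DS}, we compare the profile with an explicit polynomial by estimating a residual. A tilde denotes a quantity formed from $\tilde y$, for example $\tilde y_1=(D+\zeta)\tilde y$.

The residual $\Delta\tilde y+i\alpha\tilde y_1+n|\tilde y|^2\tilde y$ is a polynomial in $\theta$. Expand it with $2T_jT_k=T_{j+k}+T_{|j-k|}$, taking $n=3.55571$ and $\alpha=0.917356$. Each coefficient has modulus below $5\times10^{-5}$, and the moduli sum to less than $3\times10^{-4}$. For the exact parameters the residual is therefore bounded by $\varepsilon=4\times10^{-4}$. The same expansion gives
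\[
|\tilde y|^2=0.4625-0.4630T_1+0.0731T_2\pm0.003,\qquad |\tilde y_1|\le1.5,
\]
and hence $|\tilde y|\le0.105+0.9z$.

Put $Z=0.11+0.9z$. On $[0,3]$ this explicit function satisfies
\[
nr^2Z^2\le2.8,\qquad \max(3nZ^2-1,\,1)\le\frac{12}{r(1+r)} .
\]
The maximum on the left bounds the Lipschitz constant of $y\mapsto n|y|^2y-y$ on the disc $|y|\le Z$. The equation for $\chi=r(y-\tilde y)$ has principal part $\chi''+i\alpha r\chi'$ and zero initial data. As long as $|y|\le Z$, it gives
\[
|\chi'(r)|\le\int_0^r\Big(\frac{12|\chi|}{r'(1+r')}+\varepsilon r'\Big)dr' .
\]
The function $\varepsilon(r^3+r^4)/6$ satisfies this relation with equality. By comparison,
\begin{equation}\label{err}
|y-\tilde y|\le\tfrac\varepsilon6(r^2+r^3)\le0.0024,\qquad |y_1-\tilde y_1|\le\varepsilon(0.69r^2+0.85r^3)\le0.0117 .
\end{equation}
In particular $|y|<Z$, so these bounds and $R\le2.8$ hold on all of $[0,3]$.

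At $r=3$ we have $\tilde y=0.18944-0.18682i$ and $\tilde y_1=0.02020+0.04851i$, up to $2\times10^{-5}$. Thus
\begin{equation}\label{at3}
|y|\le0.2685,\qquad |y_1|\le0.0643,\qquad 2.22\le R\le2.308\qquad(r=3).
\end{equation}

\subsection{The region $r\ge3$}

The function $f=rQ$ obeys two standard identities (see, e.g., \cite{Sulem}), obtained by multiplying its equation by $\bar f$ and $\bar f'$:
\[
rR-\int_0^rR\,dr=-2\beta\im\bar ff',\qquad \Big(|f'|^2-R+\frac{R^2}{2r^2}\Big)'=-\frac{R^2}{r^3}.
\]
By Eq.~(\ref{at3}), the bracket is negative at $r=3$, and so it stays negative. At a first point $r>3$ with $\rho=1$ we would have $|f'|\le r/\sqrt2$ and $\int_0^rR\,dr\le r^3/3$. The first identity would then give $\frac23r^3\le\sqrt2\beta r^2$, which is false. Hence $\rho<1$ for $r\ge3$.

Define the fluxes $F_j=r(2\im\bar Q_jDQ_j+\alpha r^2|Q_j|^2)$. Multiply Eq.~(\ref{second}) by $\bar Q_j$, take imaginary parts and use the decay. This gives
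\[
F_1(r)\ge\int_r^\infty(3\alpha-2\rho)|Q_1|^2,\qquad
F_2(r)\ge\int_r^\infty\big[(7\alpha-2\rho)|Q_2|^2-12|Q||Q_1|^2|Q_2|\big].
\]
On the other hand, Eq.~(\ref{first}) gives
\begin{equation}\label{flux}
F_j\le r\big(2|Q_j||h_j|-(\alpha r^2-2\beta)|Q_j|^2\big)\le\frac{r|h_j|^2}{\alpha r^2-2\beta}.
\end{equation}
By Eq.~(\ref{at3}), $F_1(3)\le0.0871n$ and $F_2(3)\le0.357n$.

In the rest of this subsection, norms refer to $r\ge3$. From $\rho<1$ we first get $\|Q_1\|\le0.643$. Since $(r^\zeta Q)'=r^{i\beta}Q_1$, it follows that $r|Q|\le1.52+0.643\sqrt{1/3-1/r}$. This gives $\rho\le0.265$, and therefore $|\Gamma|\le0.3(\alpha r^2-2\beta)$. Using $F_1\ge0$ in Eq.~(\ref{flux}), we arrive at
\begin{equation}\label{out}
\rho\le0.265,\qquad|Q_1|\le0.6|Q|\qquad(r\ge3).
\end{equation}
The flux inequalities now give $2.222\|y_1\|^2\le0.0871$ and $5.89\|y_2\|^2\le0.357+0.38\|y_2\|$. Thus
\begin{equation}\label{outnorm}
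\|y_1\|\le0.199,\qquad\|y_2\|\le0.281 .
\end{equation}

\subsection{Proof of Lemma~\ref{coercive}}

The ground state substitution with $z^q$ gives
\begin{equation}\label{hardy}
\int|\nabla w|^2\ge\frac49\int\big[4q(q+1)z^2-2q(2q+2-d)z\big]|w|^2
\end{equation}
with $d=3$. If all spherical means of $w$ vanish, the substitution with $rz^q$ gives the same inequality with $d=5$. For $q=5/2$ and $d=3$ we obtain
\[
G(w)\ge\int\big[\tfrac49(35z^2-20z)+5-3\rho\big]|w|^2 .
\]
For $r\le3$ the bracket is at least $6.9z^2-11.01z+4.87>0$. For $r\ge3$ it is positive by Eq.~(\ref{out}). This proves the first claim.

For the second claim put $e=(2+i)/\sqrt5$ and
\[
g=(4-i)y_1+i\alpha Dy_1=[5-i(1+3\alpha)]y_1+i\alpha y_2 .
\]
By Eq.~(\ref{second}), $G(Q_1,w)=\re\int\overline{(5Q_1+i\alpha Q_2)}\,w$. The two constraints therefore imply $\re\int\bar gw=0$. Define
\begin{align*}
P_1&=3+\tfrac49(16z^2-2z)-2\rho+\tfrac45\re\bar QQ_1,&
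P_2&=(1+2i\beta)Q^2-\tfrac25QQ_1-\tfrac{32}9e^2z^2,\\
P_3&=(2+i)z^3-g/5,&\mu&=P_1-|P_2| .
\end{align*}
In the next subsection we verify that
\begin{equation}\label{final}
\mu\ge0.79,\qquad\int_0^\infty\frac{|P_3|^2}{\mu}\le0.227 .
\end{equation}

Write $w=e(u+iv)$ with real $u,v$. From the definition of $B$,
\begin{equation}\label{Blow}
B(w)\ge\int|\nabla w|^2+\mu|w|^2-\tfrac49(24z^2-2z)u^2-\tfrac49(8z^2-2z)v^2 .
\end{equation}
The form $B$ is the sum of its values on the radial part of $w$ and on the remainder. On the remainder we use Eq.~(\ref{hardy}) with $d=5$ and $q=9/4$:
\[
B(w)\ge\int\big[\mu+\tfrac19(21z^2-19z)\big]|w|^2\ge0.3\int|w|^2 .
\]

For radial $w$, the term in $v^2$ is absorbed by Eq.~(\ref{hardy}) with $d=3$ and $q=1$. For $u=zh$ the same substitution gives
\[
\int\big[u'^2-\tfrac49(8z^2-2z)u^2\big]=\int z^2h'^2 .
\]
In the variable $z$, the measure $z^4r^2dr$ is a multiple of the Jacobi weight $z^{3/2}(1-z)^{1/2}dz$. The right-hand side is $16/9$ times the associated Dirichlet form, whose eigenvalues are $k(k+3)$. Hence
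\[
\int u'^2\ge\frac49\int(24z^2-2z)u^2-\frac{64}9\,\frac{(\int z^3u)^2}{\int z^4},\qquad\int z^4=\frac{27\pi}{256}.
\]
The constraint gives $\sqrt5\int z^3u=\re\int\bar P_3w$. By the Cauchy-Schwarz inequality and Eq.~(\ref{final}),
\[
B(w)\ge\Big(1-\frac{16384}{1215\pi}\times0.227\Big)\int\mu|w|^2 .
\]
The prefactor is positive because $1215\pi/16384>0.232$. This proves the lemma.

\subsection{Verification of Eq.~(\ref{final})}

For $r\ge3$, Eq.~(\ref{out}) gives $\mu\ge3-\frac1{18}-0.265(2+2.4+0.72)>1.58$. By Eq.~(\ref{outnorm}), $\|g\|\le1.51$ there. Since $z\le\frac15(3/r)^{3/2}$, we also have $\|(2+i)z^3\|\le0.038$. This region contributes at most $0.34^2/1.58<0.074$ to the integral.

For $r\le3$, the Chebyshev expansions of $\tilde P_1,\tilde P_2,\tilde P_3$ begin with
\begin{align*}
p_1&=3.175-1.103T_1+0.594T_2-0.081T_3,\\
p_2&=(0.801+1.189i)+(0.177-1.919i)T_1-(0.581-0.301i)T_2+(0.046+0.056i)T_3,\\
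p_3&=(0.244+0.102i)-(0.471+0.173i)T_1+(0.228+0.055i)T_2-(0.039-0.001i)T_3 .
\end{align*}
The remainders, including rounding, are at most $0.004$, $0.012$ and $0.0035$. We interpolate the $p_i$ linearly between the points $\theta_j=-1+j/4$. On each cell the interpolation error is at most $\max|\partial_\theta^2p_i|/128$. This is at most $0.061$ for $p_1$ and $p_2$ together, and at most $0.018z$ for $p_3$.

Since $r^2Z$ is increasing, Eq.~(\ref{err}) gives
\[
|\mu-\tilde\mu|\le n\big[8.8Z|y-\tilde y|+1.2\big(|\tilde y_1||y-\tilde y|+Z|y_1-\tilde y_1|\big)\big]<0.06 .
\]
The errors in $\mu$ thus total less than $0.14$. So $\mu$ is bounded below by the linear interpolant of the numbers $\mu_j\le(p_1-|p_2|)(\theta_j)-0.14$ in the table, and in particular $\mu\ge0.79$. The last row bounds the integral $V_j$ of the $j$th hat function against $r^2dr$.
\[
\begin{array}{c|ccccccccc}
j&0&1&2&3&4&5&6&7&8\\\hline
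\mu_j&1.45&1.12&0.90&0.79&0.79&0.91&1.13&1.45&1.86\\
|p_3(\theta_j)|^2\le&1.08&0.422&0.133&0.028&0.0025&0.0023&0.0046&0.0040&0.0017\\
V_j\le&0.017&0.071&0.135&0.24&0.40&0.71&1.4&3.2&3.0
\end{array}
\]
The function $|p|^2/\mu$ is jointly convex in $(p,\mu)$. The interpolant $p_3^{\rm lin}$ therefore satisfies
\[
\int_0^3|p_3^{\rm lin}|^2/\mu\le\sum_jV_j|p_3(\theta_j)|^2/\mu_j<0.09 .
\]

Finally, Eq.~(\ref{first}) gives $g=(3-i+\alpha^2r^2)y_1-i\alpha\Gamma y$. The same formula holds for $\tilde g$ up to $\alpha r^2\varepsilon$. With Eq.~(\ref{err}) and $nr^2Z^2\le2.8$ we find
\[
|g-\tilde g|\le\varepsilon(4.7r^2+4.3r^3+0.6r^4+0.72r^5).
\]
The right-hand side has norm at most $0.246$ on $[0,3]$. There $\|1\|=3$ and $\|z\|<1.1$, so
\[
\|P_3-p_3^{\rm lin}\|\le0.246/5+3\times0.0035+1.1\times0.018<0.08 .
\]
The region $r\le3$ contributes at most $(0.3+0.08/\sqrt{0.79})^2<0.153$. Adding the two regions gives Eq.~(\ref{final}).

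\end{document}
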